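\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Hopf and Kervaire invariant one on narrow complexes]
{Hopf and Kervaire invariant one on narrow complexes, and $\pi$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elements of Hopf invariant one and of Kervaire invariant one exist in only
finitely many dimensions. We show that both exist in every dimension $2^j-1$,
respectively $2^j-2$, once the sphere is replaced by a complex whose cells occupy
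a range of $O(2^{j/2})$ dimensions. It follows that
\begin{itemize}
\item for every $j\ge 6$ there is a closed smooth manifold of dimension $N=2^j-2$
and Kervaire invariant one whose normal bundle is induced from a complex of
dimension less than $3\sqrt N$;
\item the Kervaire sphere of dimension $N-1$ lies in the inertia group of a linear
sphere bundle over a manifold of dimension $O(\sqrt N)$;
\item for infinitely many $n$ there are $2n$-dimensional $\pi$-manifolds of
connectivity greater than $n-3\sqrt n$ which are homotopy equivalent but not
homeomorphic.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

By Adams \cite{Ad}, the operation $Sq^{2^j}$ detects a stable map
$S^{2^j-1}\to S^0$ only if $j\le 3$. By Browder \cite{Br}, a framed manifold of
Kervaire invariant one has dimension $2^j-2$ and corresponds to the class
$h_{j-1}^2$ in the Adams spectral sequence. Such manifolds exist exactly when
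$2\le j\le 7$. The last steps in the proof of this are due to Hill, Hopkins and
Ravenel \cite{HHR} and to Lin, Wang and Xu \cite{LWX}.

These classes govern how much of a highly connected $\pi$-manifold (a closed
smooth stably parallelizable manifold) is seen by its homotopy type. Fang and Pan
\cite{FP} study $(n-2)$-connected $2n$-dimensional $\pi$-manifolds by means of a
secondary Brown--Kervaire form. They conclude that the homotopy type determines the
homeomorphism type, under the restriction that $n+2$ is not a power of $2$.

When the connectivity is lowered, the spheres in the middle of the manifold are
replaced by a complex whose cells fill a range of dimensions. One is then led to
ask how wide this range can be before the non-existence theorems fail. Stability
phenomena in manifold theory usually persist in a range proportional to the
dimension. The purpose of this paper is to show that these two do not. They fail
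within the square root of the dimension.

Throughout, $j\ge6$, and we put
\[
\ell=\ell_j=2^{\lceil j/2\rceil}+2^{\lfloor j/2\rfloor}-3 .
\]
Note that $\ell+3<2.13\cdot 2^{j/2}$ and that $\ell\le 2^{j-2}-3$.

\begin{defn}
A finite spectrum or pointed complex $T$ is \emph{narrow} if its cells, apart from
the base point, have dimensions in the interval $[2^j-1-\ell,\ 2^j-1]$.
\end{defn}

The basic result is the following.

\begin{thm}\label{T:hopf}
For every $j\ge 6$ there are a narrow complex $T$ and a stable map $f:T\to S^0$
such that $Sq^{2^j}$ is nonzero on the bottom class of the mapping cone of $f$.
\end{thm}

Each classical form of the Hopf invariant problem has a counterpart.

\begin{cor}\label{C:forms}
{\rm(a)} For $n=2^j$ there is a space $X\cup e^{2n}$, where $X$ has cells in
dimensions $n,\dots,n+\ell$, with a class $x\in H^n(X\cup e^{2n};\F_2)$ such that
$x^2\ne0$.

{\rm(b)} For $n=2^j-1$ there are a complex $X$ with cells in dimensions
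$n,\dots,n+\ell$ and a class $\iota\in\pi_n(X)$, nonzero in mod $2$ homology, whose
Whitehead square $[\iota,\iota]$ is zero.

{\rm(c)} The Stiefel--Whitney class $w_{2^j}$ is nonzero on the
$(2^j-\ell-1)$-connected cover of $BG$. It is zero on the corresponding cover of
$BTop$.
\end{cor}

\begin{rem}
The earlier constructions known to us give a width proportional to $2^j$.
Mahowald's maps from Brown--Gitler spectra \cite{Ma} have width $2^{j-3}-1$.
Extended powers of a Kervaire class, as in \cite{BJM}, improve the constant.

Miller \cite[\S1.3]{Mi} asks for the least length, in the sense of Christensen
\cite{Ch}, of a spectrum on which $Sq^{2^j}$ is nonzero. The proof of Theorem
\ref{T:hopf} gives the bound $\frac32\cdot2^{j/2}$; see Remark \ref{R:length}.
There is no conflict with Kuhn's local realization conjecture \cite{Ku}, in which
$Sq^{2^j}$ has to carry one cluster of cells isomorphically onto another.
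\end{rem}

Now let $Q$ be a closed manifold of dimension $2n$ whose stable normal bundle is
induced by a given map to a complex $B$ of dimension less than $n$. Then $Q$ has a
preferred Wu orientation, and so a Kervaire invariant in $\Z/2$ \cite{Br,Bn}. When
$B$ is a point this is the classical invariant.

\begin{thm}\label{T:kerv}
Let $j\ge6$ and $N=2n=2^j-2$, and let $B$ be the $\ell$-skeleton of $BSO$. There is
a closed simply connected smooth $N$-manifold $Q$ whose stable normal bundle is
induced from $B$ and whose Kervaire invariant is one. It can be chosen with
$H_i(Q;\Z)=0$ for $\ell<i<N-\ell$, $i\neq n$.
\end{thm}

The Kervaire sphere $\Sigma_K$ of dimension $2^j-3$ is exotic for $j\ge8$
\cite{HHR}. Nevertheless:

\begin{thm}\label{T:inertia}
For every $j\ge6$ there is a linear sphere bundle over a closed simply connected
manifold of dimension $2\ell+1$ whose total space $E$ has dimension $2^j-3$ and
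admits an orientation preserving diffeomorphism $E\,\#\,\Sigma_K\cong E$.
\end{thm}

\begin{rem}
Cohen, Jones and Mahowald \cite{CJM} found manifolds of Kervaire invariant one in
all dimensions $2^j-2$ which immerse in codimension two. They bound the rank of the
normal bundle, whereas Theorem \ref{T:kerv} bounds the dimension of the space it
comes from. Brown and Steer \cite{BS} showed that the Kervaire sphere of dimension
$2n-1$ is absorbed by the unit tangent bundle of $S^n$, where the base has about
half the total dimension. A different sense in which $h_{j-1}^2$ comes close to
surviving is due to Lin \cite{Lin}, who shows that the length of the differential
it supports tends to infinity.
\end{rem}

Finally we return to $\pi$-manifolds.

\begin{thm}\label{T:pi}
Let $j\ge 6$, let $2^{j-1}\le k\le 2^j-2\ell-2$, and put $m=k+2^j-1$. There are
$(k-1)$-connected $\pi$-manifolds $M$ and $M'$ of dimension $m$ which are homotopy
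equivalent but not homeomorphic.

In particular, for $n=2^j-2-\ell$ there is such a pair of dimension $2n$ and
connectivity $n-2-\ell>n-3\sqrt n$.
\end{thm}

Thus there is no $\varepsilon>0$ for which $(1-\varepsilon)n$-connected
$\pi$-manifolds of dimension $2n$ are determined by their homotopy types for all
large $n$. This remains so if one excludes the $n$ for which $n+2$ is a power of $2$.

\begin{rem}
We do not prove that the square root is optimal. The only lower bound we have is
that, for $j\ge8$, the number $\ell$ in Theorem \ref{T:hopf} cannot be replaced by
$0$ or $1$; see Remark \ref{R:lower}. We do not know whether the least possible
width tends to infinity.
\end{rem}

Theorem \ref{T:hopf} combines two known constructions. The first is Mahowald's use
of the top class in a Snaith summand of a double loop space \cite{Ma}. The second
is the family of James--Hopf fibrations and Thom spectra in the proof of the
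nilpotence theorem by Devinatz, Hopkins and Smith \cite[\S3]{DHS}. The first gives
a source of width about $2^b$ and the second a target of width about $2^a$. Our
observation is that together they realize $Sq^{2^{a+b}}$.

The passage to manifolds rests on the work of Adams, Browder and Brown. Kervaire
classes appear as a source of tangentially homotopy equivalent, non-homeomorphic
manifolds in the work of Madsen, Taylor and Williams \cite{MTW}, and our examples
follow that pattern. The functional operation which separates $M$ from $M'$ is the
analogue of the operation $Sq^{n+2}$ in the tower of \cite{FP}. No result of
\cite{FP} is used.

The paper is arranged in four further sections.

In \S\ref{S:inv} we attach two cohomology classes to a map out of a narrow complex
and state their properties.

In \S\ref{S:stable} we carry out the construction and prove Theorem \ref{T:hopf}.

In \S\ref{S:kerv} we prove Theorems \ref{T:surg}, \ref{T:kerv} and \ref{T:inertia}.

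In \S\ref{S:pi} we prove Theorem \ref{T:pi}.

\section{Two invariants of narrow maps}\label{S:inv}

We use the following conventions.

(i) Homology and cohomology have coefficients in $\F_2$ unless others are shown,
and $\A$ is the mod $2$ Steenrod algebra.

(ii) A pointed space and its suspension spectrum have the same name. The
Spanier--Whitehead dual of $X$ is $X^\vee$, and the mapping cone of $f$ is $C_f$.
By the Freudenthal theorem every narrow spectrum is the suspension spectrum of a
narrow complex.

(iii) \emph{Filtration} means mod $2$ Adams filtration. It is preserved by the
duality isomorphisms between groups of stable maps.

(iv) We identify $SG$ with the degree one component of
$\Omega^\infty\Sigma^\infty S^0$. A stable map $f:T\to S^0$, with $T$ a connected
space, thus corresponds to a map of spaces $1+f:T\to SG$.

(v) $N=2^j-2$.

\begin{lem}\label{L:gap}
Let $\alpha:X\to Y$ be a map of finite spectra. Suppose that
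$2^j-1-\ell\le \dim e-\dim e'\le 2^j-1$ for all cells $e$ of $X$ and $e'$ of $Y$.
Then $\alpha$ has filtration at least one. It has filtration exactly one if and
only if $Sq^{2^j}$ acts nontrivially on $H^*(C_\alpha)$.
\end{lem}

\begin{proof}
For reasons of degree $\alpha^*=0$, and the extension
\[
0\to H^*(\Sigma X)\to H^*(C_\alpha)\to H^*(Y)\to0
\]
has a unique splitting as graded vector spaces. The degrees in $H^*(\Sigma X)$
exceed those in $H^*(Y)$ by more than $2^{j-1}$ and by at most $2^j$. So, among the
generators $Sq^{2^i}$ of $\A$, only $Sq^{2^j}$ can lead from the summand $H^*(Y)$ to
the summand $H^*(\Sigma X)$. Moreover $Sq^{2^j}$ acts trivially within each summand.
Hence the extension splits over $\A$ if and only if $Sq^{2^j}=0$. The extension
splits if and only if $\alpha$ has filtration at least two.
\end{proof}

We recall the decomposition theorem of Adams \cite{Ad}. For $0\le r\le s<j$ with
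$r\ne s-1$ there is a stable secondary operation $\Phi_{r,s}$ of degree
$2^r+2^s-1$. It belongs to the generator dual to $h_rh_s$ in a minimal resolution of
$\F_2$ over $\A$. If $Sq^{2^i}x=0$ for all $i<j$, then these operations are defined
on $x$, and modulo indeterminacy
\begin{equation}\label{E:adams}
Sq^{2^j}x=\sum a_{r,s}\Phi_{r,s}(x),\qquad a_{r,s}\in\A,\quad a_{j-1,j-1}=Sq^1 .
\end{equation}

Let $T$ be narrow, let $f:T\to S^0$ be a stable map, and let $x\in H^0(C_f)$ be the
generator. The positive degrees in which $H^*(C_f)$ can be nonzero lie in
$[2^j-\ell,2^j]$. So $Sq^{2^i}x=0$ for $i<j$, and therefore every element of $\A$ of
positive degree less than $2^j$ kills $x$. The indeterminacy of $\Phi_{r,s}(x)$
consists of primary operations of degree less than $2^j$ applied to the groups
$H^{2^i-1}(C_f)$ with $i<j$. It is therefore zero.

\begin{defn}
Using $H^{i+1}(C_f)\cong \widetilde H^i(T)$ for $i\geq0$, put
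\[
\omega(f)=Sq^{2^j}x\in H^{N+1}(T),\qquad \kappa(f)=\Phi_{j-1,j-1}(x)\in H^N(T).
\]
\end{defn}

By Lemma \ref{L:gap}, $\omega(f)=0$ if and only if $f$ has filtration at least two.

\begin{prop}\label{P:sq1}
$\omega(f)=Sq^1\kappa(f)$.
\end{prop}

\begin{proof}
The other operations in \eqref{E:adams} have positive degree at most
$2^{j-1}+2^{j-3}-1$. This is less than $2^j-\ell$, so they take values in zero
groups.
\end{proof}

The next theorem is Browder's theorem with coefficients in a narrow complex. It is
proved in \S\ref{S:kerv}.

\begin{thm}\label{T:surg}
Let $T$ be a narrow complex, let $f:T\to S^0$ be a stable map, and let $u:P\to T$ be
a map from a closed smooth $N$-manifold. The normal map to $P$ determined by
$(1+f)\circ u:P\to SG$ has Kervaire surgery obstruction
$\langle\kappa(f),u_*[P]\rangle$.
\end{thm}

\begin{cor}\label{C:top}
If $T$ is a narrow complex and $1+f:T\to SG$ lifts to $STop$, then $\kappa(f)=0$ and
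$\omega(f)=0$. In particular $f$ has filtration at least two.
\end{cor}

\begin{proof}
The composite $T\to SG\to G/Top$ is null-homotopic. The Kervaire obstruction of a
normal map depends only on its class in $[P,G/Top]$ \cite{KS,BMM}, so it vanishes for
every $u$. By Thom's theorem every class in $H_N(T)$ has the form $u_*[P]$. Hence
$\kappa(f)=0$, and Proposition \ref{P:sq1} applies.
\end{proof}

\begin{rem}\label{R:lower}
Suppose that $T$ has cells only in dimensions $N$ and $N+1$ and that
$\omega(f)\ne0$. Then $\kappa(f)\neq 0$, so the restriction of $f$ to some $N$-cell
is detected by $h_{j-1}^2$. By \cite{HHR} this forces $j\le7$.
\end{rem}

We can already deduce Corollary \ref{C:forms} from Theorems \ref{T:hopf} and
\ref{T:surg}. We use the fact, evident from \S\ref{S:stable}, that the complex $T$ of
Theorem \ref{T:hopf} can be chosen with $H^{N+1}(T)=\F_2$.

\begin{proof}[Proof of Corollary \ref{C:forms}]
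For $n=2^j$ or $2^j-1$, choose a complex $X$ with cells in dimensions
$n,\dots,n+\ell$ which is stably equivalent to $\Sigma^{n+2^j-1}T^\vee$. Then
$H^n(X)=\F_2$. The dual of $f$ is a class $\alpha\in\pi^s_{n+2^j-1}(X)$ of filtration
one. By Lemma \ref{L:gap}, $Sq^{2^j}$ is nonzero on $H^n(C_\alpha)$.

(a) By the Freudenthal theorem $\alpha$ comes from $\pi_{2n-1}(X)$. In the mapping
cone we have $x^2=Sq^nx\ne0$.

(b) Here $\alpha$ comes from $\pi_{2n+1}(\Sigma X)$, and the bottom class of the
mapping cone has nonzero square. So in the EHP sequence
\[
\pi_{2n+1}(\Sigma X)\xrightarrow{H}\pi_n(X)\otimes\pi_n(X)\xrightarrow{P}\pi_{2n-1}(X)
\]
the element $H(\alpha)$ is nonzero modulo $2$. The group $\pi_n(X)_{(2)}$ is cyclic,
generated by some $\iota\in\pi_n(X)$. Hence $P(\iota\otimes\iota)=\pm[\iota,\iota]$
has odd order. It is also killed by $2$, since $n$ is odd.

(c) The spherical fibration over $\Sigma T$ with clutching function $1+f$ has Thom
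spectrum $C_f$. So its class $w_{2^j}$ is the suspension of $\omega(f)$. This proves
the first assertion. A nonzero class of degree $2^j$ on a $(2^j-\ell-1)$-connected
space is detected on a finite complex with cells in dimensions $2^j-\ell,\dots,2^j$.
Such a complex is the suspension of a narrow complex, so the second assertion follows
from Corollary \ref{C:top}.
\end{proof}

\section{Some stable homotopy theory of loop spaces}\label{S:stable}

Put $a=\lceil j/2\rceil$, $b=\lfloor j/2\rfloor$ and $q=2^{a-1}$. We identify
$\Omega S^3$ with the James construction $J(S^2)$, whose $r$-th stage $J_r$ has one
cell in each of the dimensions $0,2,\dots,2r$. Let $\xi$ be the stable vector bundle
classified by the loop map
\[
\Omega S^3=\Omega SU(2)\to\Omega SU\simeq BU .
\]
Its pullback along the multiplication $(S^2)^r\to\Omega S^3$ is an external sum of
$r$ bundles over $S^2$, each with $w_2\neq0$. Therefore
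\begin{equation}\label{E:w}
w_{2r}(\xi)\ne0\ \text{ in }\ H^{2r}(\Omega S^3)=\F_2\quad\text{for all } r .
\end{equation}
Thom spectra are normalized to have their Thom classes in degree zero.

Let $H:\Omega S^3\to\Omega S^{2q+1}$ be the $q$-th James--Hopf map. Let $F$ be the
pullback along $H$ of the path fibration of $\Omega S^{2q+1}$. The projection
$p:F\to\Omega S^3$ has fibre
\[
Z=\Omega^2S^{2q+1}.
\]
The next two lemmas are standard.

\begin{lem}\label{L:james}
The inclusion $J_{q-1}\subset\Omega S^3$ lifts to a $2$-local equivalence
$J_{q-1}\to F$.
\end{lem}

\begin{proof}
The map $H$ is constant on $J_{q-1}$, which gives the lift. The integral cohomology
rings of $\Omega S^3$ and $\Omega S^{2q+1}$ are divided power algebras, with bases
$\gamma_i$ and $\gamma_i'$, and $H^*\gamma_1'=\gamma_q$. Hence
\[
H^*\gamma_i'=\frac{(qi)!}{i!\,(q!)^i}\,\gamma_{qi}.
\]
The coefficient is odd because $q$ is a power of $2$. So $H^*(\Omega S^3)$ is free over
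$H^*(\Omega S^{2q+1})$ on $\gamma_0,\dots,\gamma_{q-1}$. By the Eilenberg--Moore spectral
sequence these classes restrict to a basis of $H^*(F)$. Both spaces are simply
connected and of finite type, and the lemma follows.
\end{proof}

\begin{lem}\label{L:snaith}
The suspension spectrum of $Z$ has a finite summand $D$ with cells in dimensions
$2^j-2^b,\dots,2^j-1$ and with $H_{2^j-1}(D)=\F_2$. The generator $z$ of this group has
nonzero homology suspension $\sigma_*z\in H_{2^j}(\Omega S^{2q+1})$.
\end{lem}

\begin{proof}
By Snaith \cite{Sn}, $Z$ splits stably as a wedge of spaces $D_r$, $r\ge1$. Here $D_r$
is the Thom space of a vector bundle of rank $r(2q-1)$ over the space of unordered
configurations of $r$ points in the plane. That space has the homotopy type of a
finite complex of dimension $r-1$. Take $D=D_{2^b}$. Since $2q\cdot2^b=2^j$, its cells
lie in the stated range.

By \cite{CLM}, $H_*(Z)=\F_2[z_0,z_1,\dots]$, where $z_{i+1}=Q_1z_i$ and $z_i$ has degree
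$2^{i+1}q-1$ and weight $2^i$. The homology of $D_r$ is the part of weight $r$. A monomial
of weight $2^b$ with $t$ factors has degree $2^j-t$, so $z=z_b$ spans $H_{2^j-1}(D)$.
Finally $\sigma_*Q_1z_i=(\sigma_*z_i)^2$. Thus $\sigma_*z_b=y^{2^b}$ in
$H_*(\Omega S^{2q+1})=\F_2[y]$.
\end{proof}

Let $K$ be the Thom spectrum of $\xi|J_{q-1}$. It has one cell in each of the
dimensions $0,2,\dots,2^a-2$.

\begin{prop}\label{P:phi}
There is a stable map $\varphi:D\to K$ such that $Sq^{2^j}$ is nonzero on the bottom
class of $C_\varphi$.
\end{prop}

\begin{proof}
Since $p$ is constant on $Z$, it extends to a map $\bar p:F\cup CZ\to\Omega S^3$ which
is constant on the cone. Let $Y$ be the Thom spectrum of $\bar p^*\xi$, and let $F^\xi$
be that of $p^*\xi$. The bundle is trivialized over $CZ$, so there is a cofibre
sequence of spectra
\[
Z\xrightarrow{\ \psi\ }F^\xi\longrightarrow Y\longrightarrow\Sigma Z .
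\]

By Lemma \ref{L:james}, $H_i(F)=0$ for $i>2^a-2$. So there is a unique class
$\tilde z\in H_{2^j}(F\cup CZ)=H_{2^j}(F,Z)$ whose boundary is $z$. Write
$\mathcal P$ for the path space of $\Omega S^{2q+1}$. The square of pairs
\[
\begin{array}{ccc}
(F,Z)&\longrightarrow&(\mathcal P,Z)\\
{\scriptstyle p}\downarrow& &\downarrow\\
(\Omega S^3,*)&\xrightarrow{\ H\ }&(\Omega S^{2q+1},*)
\end{array}
\]
commutes. By the definition of the homology suspension,
$H_*\bar p_*\tilde z=\sigma_*z$, which is nonzero. Hence $\bar p_*\tilde z$ is the
generator of $H_{2^j}(\Omega S^3)$. By \eqref{E:w},
\[
\langle w_{2^j}(\bar p^*\xi),\tilde z\rangle=1 .
\]
In other words, $Sq^{2^j}$ of the Thom class of $Y$ is nonzero on the class in
$H_{2^j}(Y)$ which maps to $\Sigma z\in H_{2^j}(\Sigma Z)$.

Since $z$ comes from $D$, this class comes from the mapping cone of $\psi|D$. So
$Sq^{2^j}$ is nonzero on the bottom class of that mapping cone. By Lemma \ref{L:james}
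the map $K\to F^\xi$ is a $2$-local equivalence. As $D$ is finite, an odd multiple of
$\psi|D$ lifts to a map $\varphi:D\to K$. The mapping cones of $\varphi$ and $\psi|D$
have isomorphic cohomology over $\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hopf}]
Put $T=D\wedge K^\vee$, and let $f:T\to S^0$ be adjoint to $\varphi$. The cells of $T$
have dimensions between
\[
(2^j-2^b)-(2^a-2)=2^j-1-\ell\qquad\text{and}\qquad 2^j-1 .
\]
So $T$ is narrow, and $H^{2^j-1}(T)=\F_2$. Lemma \ref{L:gap} applies both to $\varphi$
and to $f$. By Proposition \ref{P:phi}, $\varphi$ has filtration exactly one. Hence so
has $f$, and therefore $Sq^{2^j}$ is nonzero on $H^0(C_f)$.
\end{proof}

\begin{rem}\label{R:length}
The cells of $C_\varphi$ lie in at most $2^{a-1}+2^b\le\frac32\cdot 2^{j/2}$ different
dimensions. So $C_\varphi$ is built from wedges of spheres in at most that many steps.
This is the bound on length stated in the introduction.
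\end{rem}

\section{Proofs of Theorems \ref{T:surg}, \ref{T:kerv} and \ref{T:inertia}}\label{S:kerv}

In this section $n=2^{j-1}-1$, so that $N=2n$. Let $BO\langle v_{n+1}\rangle$ be the
fibre of the Wu class $v_{n+1}$ on $BO$, and let $W$ be its Thom spectrum. A \emph{Wu
orientation} of a manifold is a lift of its normal bundle to $BO\langle v_{n+1}\rangle$.
Every closed $N$-manifold has one, and $\pi_N(W)$ is the bordism group of Wu oriented
$N$-manifolds. We need two known results.

\medskip
\noindent\textbf{(B1)} (Brown \cite{Bn}.) There is a homomorphism
$\beta:\pi_N(W)\to\Z/8$, whose value on $P$ is the Gauss sum invariant of a quadratic
function on $H^n(P)$. If $v_n(P)=0$, then $\beta(P)$ is $4$ times the Arf invariant,
which is by definition the Kervaire invariant of $P$. If $P'\to P$ is a degree one
normal map and $P'$ has the induced Wu orientation, then $\beta(P')-\beta(P)$ is $4$
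times the Kervaire surgery obstruction.

\medskip
\noindent\textbf{(B2)} (Browder \cite[\S\S6--7]{Br}; see also \cite{CJM}.) An element of
$\pi_N(W)$ of filtration at least three has $\beta=0$. An element which is represented
in the Adams $E_2$-term by the image of $h_{j-1}^2$ under the unit $S^0\to W$ has
$\beta=4$.

\medskip
For $y\in\pi_N(W\wedge T)$, let $\bar y\in H_N(T)$ be its image under the Thom class
of $W$.

\begin{prop}\label{P:beta}
Let $T$ be narrow and let $f:T\to S^0$ be a stable map. Then for all
$y\in\pi_N(W\wedge T)$,
\[
\beta\big((1\wedge f)_*y\big)=4\,\langle\kappa(f),\bar y\rangle .
\]
\end{prop}

\begin{proof}
The class $y$ lifts to $W\wedge T'$, where $T'$ is the $N$-skeleton of $T$. So we may
replace $T$ by $T'$.

The groups $\Ext_\A^s(\F_2,\F_2)$ for $s=1$ and $s=2$ are spanned by the $h_r$ and by
the $h_rh_t$. These lie in the stems $2^r-1$ and $2^r+2^t-2$. Since $\ell<2^{j-2}$, the
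only one of them whose stem lies in $[2^j-1-\ell,N]$ is $h_{j-1}^2$, in the stem $N$.
Filter $H^*(T')$ by degree. We find that the Adams $E_2$-term for maps $T'\to S^0$ is
zero in filtrations $0$ and $1$, and equals $h_{j-1}^2\cdot H^N(T')$ in filtration $2$.
By the definition of $\Phi_{j-1,j-1}$, the map $f|T'$ is represented by
$h_{j-1}^2\cdot\kappa(f)$.

Composition of maps corresponds to the Yoneda product. Hence $(1\wedge f)_*y$ has
filtration at least two. It is represented by the product of $h_{j-1}^2$ with
$(1\otimes\kappa(f))(y)\in H_0(W)=\F_2$, and the latter element is
$\langle\kappa(f),\bar y\rangle$. Now apply (B2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surg}]
Choose a Wu orientation of $P$, and let $\nu$ be its stable normal bundle. The normal
map $P'\to P$ is obtained by transversality from the composite
\[
S^N\to P^\nu\xrightarrow{\ \Delta\ }P^\nu\wedge P_+
\xrightarrow{1\wedge(\epsilon+fu)}P^\nu .
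\]
Here the first map is the Pontryagin--Thom collapse and $\epsilon:P_+\to S^0$ is the
projection. Composing with $P^\nu\to W$ gives
\[
[P']-[P]=(1\wedge f)_*y\in\pi_N(W),
\]
where $y\in\pi_N(W\wedge T)$ is the reduced bordism class of $(P,u)$. Since
$\bar y=u_*[P]$, the theorem follows from (B1) and Proposition \ref{P:beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kerv}]
We use a cell structure on $BSO$ with one $0$-cell, no $1$-cells, and finitely many
cells in each dimension. Let $MB$ be the Thom spectrum of the skeleton $B$. Since
$\ell<n$, the map $B\to BO$ has a unique lift to $BO\langle v_{n+1}\rangle$. This gives
a map $MB\to W$.

Take $f:T\to S^0$ from Theorem \ref{T:hopf}. By Proposition \ref{P:sq1},
$Sq^1\kappa(f)\ne0$. So $\kappa(f)$ is nonzero on the Bockstein of some class in
$H_{N+1}(T)$, and hence on the reduction of an integral class. By Thom's theorem an odd
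multiple of that integral class is represented by an oriented manifold. Thus there is
$y\in\pi_N(MSO\wedge T)$ with $\langle\kappa(f),\bar y\rangle=1$.

The cells of $(MSO/MB)\wedge T$ have dimension at least
$(\ell+1)+(2^j-1-\ell)>N$. So $y$ lifts to $\pi_N(MB\wedge T)$. Let $Q$ be a manifold
representing $(1\wedge f)_*y\in\pi_N(MB)$. By Proposition \ref{P:beta}, $\beta(Q)=4$.
The class $v_n(Q)$ is induced from $H^n(B)=0$, so $Q$ has Kervaire invariant one.

By surgery below the middle dimension we may assume that $Q\to B$ is $n$-connected.
Then $Q$ is simply connected and $H_i(Q;\Z)\cong H_i(B;\Z)$ for $i<n$. The remaining
groups vanish by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inertia}]
Homology and cohomology are integral in this proof. Put $d=2\ell+1$, so that $d\le n-4$.
Let $L$ be the double of a regular neighbourhood in $\R^d$ of a simplicial model of $B$.
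It is a closed simply connected $d$-manifold which has $B$ as a homotopy retract. So the
bundle over $B$ extends to $L$, and the manifold $Q$ above has a normal structure over
$L$. Since $d<n$, this bundle over $L$ has a unique Wu orientation, and $\beta$ is an
invariant of bordism over $L$. By surgery we may assume that $Q\to L$ is $n$-connected.
We still have $\beta(Q)=4$.

Now $H_i(Q)\cong H_i(L)$ for $i<n$, and $H_n(Q)\cong\pi_{n+1}(L,Q)$ is free, with a
unimodular skew-symmetric intersection form. Each element of $\pi_{n+1}(L,Q)$ is
represented by an embedded $n$-sphere with stably trivial normal bundle. Let
$\mu\in\Z/2$ record whether this normal bundle is nontrivial. Since $n$ is odd and
$n\ne1,3,7$, the function $\mu$ is a quadratic refinement of the intersection form. It
is also the obstruction to surgery over $L$ on the sphere \cite{KM,Br2}.

If $\mu$ had Arf invariant zero, surgery on half of a symplectic basis would give a
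bordant manifold with no mod $2$ homology in degree $n$. This would force $\beta(Q)=0$.
So $\mu$ has Arf invariant one. By the Whitney trick, a symplectic basis is therefore
carried by a boundary connected sum of plumbings $V\subset Q$ with
$\partial V\cong\Sigma_K$.

Since $d<n$, the map $Q\to L$ has a homotopy section. By general position we may take it
to be an embedding disjoint from $V$. Let $U$ be a closed tubular neighbourhood of it, and
put $E=\partial U$. The normal bundle has rank $N-d>d$, so it has a nowhere zero section.
This gives a disjoint parallel copy $U'$ of $U$. Reflection in the section gives an
orientation reversing diffeomorphism of $E$.

Join $U$ to $V$ by a tube which misses $U'$. Call the result $A$, and let $C$ be the
closure of $Q\setminus A$. The space $A$ is homotopy equivalent to the wedge of $L$ and
some $n$-spheres, and $H^i(Q)\to H^i(A)$ is an isomorphism for $i<N-d$. So
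\[
H_i(C)\cong H^{N-i}(Q,A)=0\qquad\text{for } i>d .
\]
By general position the inclusion $C\to Q$ is $(n-1)$-connected. So $C$ is simply
connected, and $H_i(C)\cong H_i(L)$ for $i\le d$. Hence $U'\to C$ is a homotopy
equivalence.

It follows that $C\setminus\operatorname{int}U'$ is a simply connected $h$-cobordism.
Therefore $E\cong\partial C=-(E\,\#\,\Sigma_K)$. Since $E\cong -E$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{T:pi}}\label{S:pi}

Fix $k$ and $m=k+2^j-1$ as in the theorem. The hypotheses on $k$ say that
\begin{equation}\label{E:ineq}
k+\ell<2^j-1-\ell\qquad\text{and}\qquad 2^j-1\le 2k-1 .
\end{equation}

Take $f:T\to S^0$ from Theorem \ref{T:hopf}. The spectrum $\Sigma^mT^\vee$ has cells in
dimensions $k,\dots,k+\ell$. So it is the suspension spectrum of a $(k-1)$-connected
finite simplicial complex of dimension $k+\ell$. By \eqref{E:ineq} this complex embeds in
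$S^{m+1}$. Let $U$ be a smooth regular neighbourhood of it, let $V$ be the closure of the
complement of $U$, and put
\[
M=\partial U=\partial V .
\]
Then $M$ is a $\pi$-manifold. By general position $V$ is simply connected and the pair
$(U,M)$ is $(2^j-1-\ell)$-connected. Hence $M$ is $(k-1)$-connected. Write $i:M\to U$ and
$c:M\to V$ for the inclusions.

Frame $M$ as a hypersurface, and let $\rho\in\pi_m^s(M)$ be its reduced Pontryagin--Thom
class. It is represented by a map of spaces $S^{m+1}\to\Sigma M$. Since $M$ bounds $U$
and $V$ as a framed manifold, $i_*\rho=0$ and $c_*\rho=0$.

By the Mayer--Vietoris sequence, the maps $i$ and $c$ and the collapse $M\to S^m$ give a
stable equivalence
\[
M\simeq U\vee V\vee S^m .
\]
Let $s_U$ and $s_V$ be the stable inclusions of the first two summands. Let
$\Delta:M\to M\wedge M$ be the diagonal. The map
\[
\delta=(i\wedge c)\Delta\rho:S^m\to U\wedge V
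\]
induces Alexander duality, so it is a Spanier--Whitehead duality. Thus $V$ is stably
equivalent to $T$ and has the homotopy type of a narrow complex. We regard $f$ as a
stable map $V\to S^0$. For any stable map $g:V\to S^0$, the dual class
$g^\sharp=(1\wedge g)\delta\in\pi^s_m(U)$ has the same filtration as $g$.

Let $\gamma:M\to S^0$ be a stable map. If the trivialization of the normal spherical
fibration of $M$ is changed by $1+\gamma:M\to SG$, then $\rho$ is replaced by
\[
\rho_\gamma=\rho+(1\wedge\gamma)\Delta\rho\in\pi^s_m(M).
\]

\begin{lem}\label{L:formula}
For every map of spaces $r:M\to U$ and every stable map $\gamma:M\to S^0$, we have
\[
r_*\rho_\gamma\equiv (rs_U)_*(\gamma s_V)^\sharp
\]
in $\pi_m^s(U)$ modulo elements of filtration at least two.
\end{lem}

\begin{proof}
The class $r_*\rho$ is represented by a map of spaces $S^{m+1}\to\Sigma U$. Its mapping
cone is a $k$-connected space of dimension $k+1+2^j$. The operation $Sq^{2^j}$ vanishes on
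$H^{k+1}$ because $k+1<2^j$, and it vanishes in higher degrees for reasons of dimension.
By Lemma \ref{L:gap}, $r_*\rho$ has filtration at least two.

Next decompose $\Delta\rho\in\pi^s_m(M\wedge M)$ by the splitting of $M$. The components
which involve the summand $S^m$ vanish by connectivity. The component in $U\wedge U$ is
$(i\wedge i)\Delta\rho=\Delta i_*\rho=0$, and likewise the component in $V\wedge V$ is
zero. What remains is $\delta$ and its transpose $\delta':S^m\to V\wedge U$. Hence
\[
r_*(1\wedge\gamma)\Delta\rho
=(rs_U\wedge\gamma s_V)\,\delta+(rs_V\wedge\gamma s_U)\,\delta' .
\]
The first term is $(rs_U)_*(\gamma s_V)^\sharp$. By \eqref{E:ineq}, the maps
$rs_V:V\to U$ and $\gamma s_U:U\to S^0$ are both zero in cohomology, for reasons of
degree. So the second term has filtration at least two.
\end{proof}

\begin{lem}\label{L:rigid}
If $1+\gamma:M\to SG$ lifts to $STop$, then $r_*\rho_\gamma$ has filtration at least two
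for every map of spaces $r:M\to U$.
\end{lem}

\begin{proof}
The manifold $M$ is $(k-1)$-connected, and $V$ has the homotopy type of a complex of
dimension at most $2k-1$, by \eqref{E:ineq}. By the Freudenthal theorem, $s_V$ is
represented by a map of spaces $V\to M$. Hence $1+\gamma s_V:V\to SG$ lifts to $STop$. By
Corollary \ref{C:top}, $\gamma s_V$ has filtration at least two. Now apply Lemma
\ref{L:formula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pi}]
Take $\gamma=fc$. Twisting the collapse map of $M$ by $1+fc$ gives a degree one normal map
to $M$, covering the trivial bundle. The map $1+fc$ extends over $V$, and $M=\partial V$.
The simply connected surgery obstruction is a bordism invariant of maps to $G/O$, so it
vanishes. By surgery \cite{Br2} we obtain a closed framed manifold $M'$ and a homotopy
equivalence $h:M'\to M$ such that
\[
h_*\rho'=\rho_{fc},
\]
where $\rho'$ is the reduced Pontryagin--Thom class of $M'$. Since $is_U$ and $cs_V$ are
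identity maps, Lemma \ref{L:formula} gives $(ih)_*\rho'\equiv f^\sharp$. Therefore
\begin{equation}\label{E:one}
(ih)_*\rho'\ \text{ has filtration exactly one.}
\end{equation}

Suppose that $\theta:M\to M'$ is a homeomorphism. The stable topological normal bundle is
unique, together with its collapse map \cite{KS}. So the framing of $M'$ gives a second
trivialization of the stable topological normal bundle of $M$, whose Pontryagin--Thom
class is $\theta^{-1}_*\rho'$. Two such trivializations differ by a map $M\to Top$. Hence
\[
\theta_*^{-1}\rho'=\pm\rho_{\gamma'}
\]
for some $\gamma'$ such that $1+\gamma'$ lifts to $STop$. Put $r=ih\theta$. Then
$(ih)_*\rho'=\pm r_*\rho_{\gamma'}$ has filtration at least two, by Lemma \ref{L:rigid}.
This contradicts \eqref{E:one}. So $M$ and $M'$ are not homeomorphic.

For the last assertion take $k=2^j-2\ell-3$, which is at least $2^{j-1}$. Then $m=2n$ with
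$n=2^j-2-\ell$, and $k-1=n-2-\ell$. Since $n\ge\frac34\cdot2^j$ and
$\ell+2<2.13\cdot2^{j/2}$, we have $\ell+2<3\sqrt n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J. F. Adams, \emph{On the non-existence of elements of Hopf invariant one},
Ann. of Math. 72 (1960), 20--104.

\bibitem{BJM} M. G. Barratt, J. D. S. Jones and M. E. Mahowald, \emph{The Kervaire
invariant problem}, Contemp. Math. 19 (1983), 9--22.

\bibitem{Br} W. Browder, \emph{The Kervaire invariant of framed manifolds and its
generalization}, Ann. of Math. 90 (1969), 157--186.

\bibitem{Br2} W. Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem{Bn} E. H. Brown, \emph{Generalizations of the Kervaire invariant}, Ann. of Math.
95 (1972), 368--383.

\bibitem{BS} E. H. Brown and B. Steer, \emph{A note on Stiefel manifolds}, Amer. J. Math.
87 (1965), 215--217.

\bibitem{BMM} G. Brumfiel, I. Madsen and R. J. Milgram, \emph{PL characteristic classes
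and cobordism}, Ann. of Math. 97 (1973), 82--159.

\bibitem{Ch} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts
and skeleta}, Adv. Math. 136 (1998), 284--339.

\bibitem{CLM} F. R. Cohen, T. J. Lada and J. P. May, \emph{The homology of iterated loop
spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{CJM} R. L. Cohen, J. D. S. Jones and M. E. Mahowald, \emph{The Kervaire invariant
of immersions}, Invent. Math. 79 (1985), 95--123.

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable
homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

\bibitem{FP} F. Fang and J. Pan, \emph{Secondary Brown--Kervaire quadratic forms and
$\pi$-manifolds}, arXiv preprint, June 2001.

\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the nonexistence of
elements of Kervaire invariant one}, Ann. of Math. 184 (2016), 1--262.

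\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math.
77 (1963), 504--537.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological
manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem{Ku} N. J. Kuhn, \emph{Topological nonrealization results via the Goodwillie tower
approach to iterated loopspace homology}, arXiv:0806.3281.

\bibitem{Lin} W. Lin, \emph{The length of Kervaire differentials in the Adams spectral
sequence}, arXiv:2612.33289.

\bibitem{LWX} W. Lin, G. Wang and Z. Xu, \emph{On the last Kervaire invariant problem},
arXiv:2412.10879.

\bibitem{MTW} I. Madsen, L. R. Taylor and B. Williams, \emph{Tangential homotopy
equivalences}, Comment. Math. Helv. 55 (1980), 445--484.

\bibitem{Ma} M. Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology 16
(1977), 249--256.

\bibitem{Mi} H. Miller, \emph{Kervaire invariant one (after M. A. Hill, M. J. Hopkins, and
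D. C. Ravenel)}, S\'eminaire Bourbaki, exp. 1029, arXiv:1104.4523.

\bibitem{Sn} V. P. Snaith, \emph{A stable decomposition of $\Omega^nS^nX$}, J. London Math.
Soc. 7 (1974), 577--583.

\end{thebibliography}

\end{document}
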